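\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ack}{\operatorname{Ack}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{On the cost of testing hereditary hypergraph properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Austin and Tao proved that every hereditary property of coloured directed hypergraphs is testable, by an infinitary argument which gives no bounds. We determine the worst-case bound for properties of order $k\ge 2$ defined by finitely many forbidden induced sub-hypergraphs. It is $\Ack_k(\Theta(1/\eps))$, where $\Ack_2$ is the tower function, $\Ack_3$ is the wowzer function, and so on.

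The upper bound holds for all finite palettes. The lower bound holds already for undirected $k$-uniform hypergraphs, and against adaptive testers with two-sided error. In particular, there is a single graph $H$ for which the induced $H$-removal lemma requires a tower of height $\Theta(1/\eps)$. Induced removal is therefore strictly more expensive than ordinary removal, for which height $O(\log(1/\eps))$ suffices.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the quantitative side of the testability theorem of Austin and Tao \cite{AT}. We shall make that theorem effective for properties with finitely many forbidden configurations, and show that the resulting Ackermann-type bound is best possible in every uniformity, up to a constant factor in its argument.

\subsection{Previous results}

Write $f^{(n)}$ for the $n$-fold iterate of $f$, and define
$$\Ack_1(n):=2^n,\qquad \Ack_{j+1}(n):=\Ack_j^{(n)}(1),$$
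with real arguments rounded down. Thus $\Ack_2(n)$ is a tower of twos of height $n$.

The induced removal lemma of Alon, Fischer, Krivelevich and Szegedy \cite{AFKS} says that a graph in which a fixed graph $H$ has induced density less than $\delta=\delta(H,\eps)$ can be made induced $H$-free by changing an $\eps$-fraction of the pairs. It was extended to all hereditary properties by Alon and Shapira \cite{AS4}, to uniform hypergraphs by R\"odl and Schacht \cite{RS}, and to coloured, directed, non-uniform hypergraphs in \cite{AT}. With infinitely many forbidden configurations the bounds can be arbitrarily bad \cite{AS3}, so the quantitative question is about finite families.

For graphs, the proof in \cite{AFKS} gives a wowzer-type bound on $1/\delta$, which Conlon and Fox \cite{CF} improved to $\Ack_2(\eps^{-O(1)})$. For the ordinary (non-induced) removal lemma, Fox \cite{Fox} obtained $\Ack_2(O(\log(1/\eps)))$. For $k$-uniform hypergraphs, Towsner \cite{Tow} proved an ordered induced removal lemma, and estimated that his argument would unwind to a bound of the order of $\Ack_{k+1}$ in our indexing.

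The lower bounds have been far smaller. To our knowledge the best ones for finite families are of the form $(1/\eps)^{\Omega(\log(1/\eps))}$, and descend from the construction of Ruzsa and Szemer\'edi \cite{RSz}; see \cite{AS2} and the surveys \cite{CF2,GS}. Gowers \cite{Gow} and Moshkovitz and Shapira \cite{MS} proved tower-type and Ackermann-type lower bounds for \emph{regularity} lemmas, but these do not give lower bounds for removal. Recently, polynomial removal was shown to fail for ordered binary matrices \cite{OAI,Wang}. The example in \cite{Wang} exhibits a gap between hitting the existing copies of a pattern and eliminating all copies, and our lower bound also rests on a gap of this kind.

\subsection{General setup}

We use the framework of \cite{AT}. A \emph{finite palette of order $k$} is a tuple $K=(K_0,\dots,K_k)$ of finite non-empty sets with $|K_k|>1$. A \emph{$K$-coloured hypergraph} $G$ on a finite set $V$ gives a colour in $K_j$ to each $j$-tuple of distinct vertices, for $0\le j\le k$. The set of these hypergraphs is $K^{(V)}$. Undirected $k$-uniform hypergraphs, or \emph{$k$-graphs}, are a special case.

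For $G,G'\in K^{(V)}$ with $|V|\ge k$, let $\dist(G,G')$ be the proportion of $k$-subsets of $V$ on which the restrictions of $G$ and $G'$ differ. For $F\in K^{([h])}$, let $t(F,G)$ be the proportion of tuples in $V^h$ which have distinct entries and induce $F$. A property is \emph{hereditary} if it is preserved by isomorphism and restriction.

\begin{definition}[Testability]
A hereditary property $\calP$ is \emph{$(\eps,h,\delta)$-testable} if the following holds. Whenever $G$ has at least $h$ vertices, and all but at most a $\delta$-fraction of its $h$-vertex restrictions obey $\calP$, there is a $G'$ obeying $\calP$ with $\dist(G,G')\le\eps$.
\end{definition}

\begin{theorem}[Austin--Tao \cite{AT}]\label{at}
For every finite palette, every hereditary $\calP$ and every $\eps>0$, there are $h$ and $\delta>0$ such that $\calP$ is $(\eps,h,\delta)$-testable.
\end{theorem}

\subsection{New positive results}

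\begin{theorem}[Effective induced removal]\label{upper}
Let $K$ be a finite palette of order $k\ge2$, and let $h\ge k$. There is a constant $C=C(K,h)$ with the following property. For every $0<\eps\le1$ and $G\in K^{(V)}$ there is $G'\in K^{(V)}$ with $\dist(G,G')\le\eps$, such that every $F$ on at most $h$ vertices with $t(F,G')>0$ satisfies
$$t(F,G)\ge 1/\Ack_k(C/\eps).$$
\end{theorem}

If $F$ is forbidden, then at least a proportion $t(F,G)$ of the $h$-vertex restrictions of $G$ fail the property. After increasing $C$ we therefore obtain an effective form of Theorem \ref{at}.

\begin{corollary}\label{effective}
A property defined by forbidden induced sub-hypergraphs on at most $h$ vertices is $(\eps,h,1/\Ack_k(C/\eps))$-testable for all $0<\eps\le 1$.
\end{corollary}

For graphs, this makes the height of the Conlon--Fox tower linear in $1/\eps$.

\subsection{New negative results}

Our main result is that these bounds are sharp.

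\begin{theorem}[Ackermann-type bounds are necessary]\label{lower}
For each $k\ge2$ there are $c>0$ and a finite family $\calF$ of $k$-graphs, consisting of a single graph when $k=2$, such that the following hold for all sufficiently small $\eps>0$.
\begin{itemize}
\item[(a)] There are arbitrarily large $k$-graphs $G$, at distance more than $\eps$ from every induced $\calF$-free $k$-graph, with $t(F,G)\le 1/\Ack_k(c/\eps)$ for all $F\in\calF$.
\item[(b)] Suppose that a randomised algorithm accepts induced $\calF$-free $k$-graphs, and rejects those at distance more than $\eps$ from this property, each with probability at least $2/3$. Then it makes at least $\Ack_k(c/\eps)$ edge queries in the worst case, even if it is adaptive and knows the number of vertices.
\end{itemize}
\end{theorem}

\begin{remark}
It follows that Fox's bound does not extend to induced graph removal, and that no single primitive recursive function bounds the induced removal lemma in all uniformities. We do not reduce $\calF$ to a single $k$-graph when $k\ge3$. We also obtain nothing about the triangle removal lemma, since the construction depends on forbidding non-edges as well as edges.
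\end{remark}

\subsection{Summary of notation}

We write $[n]=\{1,\dots,n\}$, and identify the prime field $\F_q$ with $\{0,\dots,q-1\}$. Averages and densities on finite sets are uniform. We write $\Ent$ for Shannon entropy with natural logarithms. Distances between probability laws are in total variation. We use without comment the monotonicity of $\Ack_j(n)$ in $j$ and $n$, and the inequality $\Ack_j^{(n)}(M)\le\Ack_{j+1}(n+M)$. Standard tools are collected in Appendix \ref{tools}. Sections \ref{neg} and \ref{pos} are independent of each other.

\section{Proofs of the negative results}\label{neg}

A forbidden induced configuration is a rule of inference: if certain edges and non-edges occur, then some further edge must occur. A repaired hypergraph has to obey such a rule everywhere, however sparse the edges in question may be. We use such rules to force a long computation.

Each vertex will carry a sequence of labels over rapidly growing fields. Suppose that the repaired hypergraph is forced to record all coincidences between labels over $\F_q$, on some large set of vertices. Then rules can perform arithmetic in $\F_q$, and so can address about $q$ bits of error-corrected memory per vertex. This memory holds the next label, and comparing labels bit by bit forces the hypergraph to record coincidences over an exponentially larger field. Each extra unit of arity allows the whole procedure to be placed inside a loop. The last rule forbids coincidences in the last label. It is rarely violated, but no small modification can satisfy it.

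\subsection{Registers and rich sets}

\begin{definition}[Arenas]
Let $N,n\ge1$, and let $p=q_0,q_1,\dots,q_S$ be primes with $p\ge100$ and $q_{r+1}\ge2q_r$. The corresponding \emph{arena} is the vertex set
$$V:=[N]\times\prod_{r=0}^S\F_{q_r}^{95}\times[n].$$
The first coordinate of $x\in V$ is its \emph{class} $c(x)$, and $V_c$ is the set of vertices of class $c$. The projection $\rho_r:V\to\F_{q_r}^{95}$ is called a \emph{register}.

We write the value of a register over $\F_q$ as $(y_0,\dots,y_4,u_1,u_2,u_3)$, with $y_i\in\F_q$ and $u_i\in\F_q^{30}$. Its \emph{slots} $s_1,\dots,s_{100}:V\to\F_q$ are the $95$ coordinates and the five functions $y_0+y_1\cdots y_e$ for $0\le e\le4$, numbered so that $s_1=y_1$. A \emph{fibre} is a level set of $s_1$. The \emph{fibres of $x$} are the sets $\{w:s_1(w)=s_a(x)\}$ for $a\in[100]$. The \emph{address} of a pair is
$$\varphi(x,w):=\big(u_i(x)\cdot u_i(w)\big)_{i=1}^3\in\F_q^3,$$
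and $\varphi^1$ denotes its first coordinate. For the register $\rho_0$ we write $\tau$ in place of $\varphi^1$.
\end{definition}

The class and the registers of a random vertex are independent. Every slot is uniformly distributed, and every slot other than $s_1$ remains so after conditioning on $s_1$.

A \emph{host} $\Gamma$ is either the \emph{trivial host} $V^2$, of \emph{weight} $\omega=1$, or one of the sets $\Gamma_t:=\{(x,w):\tau(x,w)=t\}$ with $t\in\F_p$, of weight $\omega=1/p$. A \emph{link} $(\Gamma,\rho,\rho')$ consists of a host, a \emph{source} $\rho=\rho_r$ and a \emph{target} $\rho'=\rho_{r'}$, where $1\le r<r'$. When a link is under discussion, $q$ and $\varphi$ refer to its source, and $s'_a$ denotes a slot of its target. Given also $j\in\F_q^3$, we put
$$\Phi_0(x,w):=\omega^{-1}\I[(x,w)\in\Gamma],\qquad \Phi_1(x,w):=q^3\I[\varphi(x,w)=j].$$
Both functions are symmetric.

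\begin{definition}[Richness]
A set $X\subset V$ is \emph{$\eta$-rich} for a collection of links if:
\begin{itemize}
\item[(R1)] for every register, no slot vanishes on $X$, and $X$ has density at least $1-2\eta$ in $V$ and in every fibre of every $x\in X$;
\item[(R2)] for every link in the collection, every $x\in X$, $j\in\F_q^3$, $c\in[N]$, and every $F$ which is either $V$ or a fibre of $x$ in the target register,
\begin{equation}\label{rich}
\E_{w\in F\cap V_c}\,\Phi_0(x,w)\Phi_1(x,w)\I_X(w)\ge\tfrac12.
\end{equation}
\end{itemize}
\end{definition}

It is essential that the constants in the next lemma do not depend on the number of registers.

\begin{lemma}[Rich sets survive deletion]\label{core}
Given $k$, $N$ and $0<\eta\le1/(10N)$, there is $\theta>0$ such that the following holds whenever $p$ is large enough in terms of $k,N,\eta$. Consider a collection of links in which each register is the source of at most $k$ links, and at most $p$ links have a non-trivial host. Then the complement of any $D\subset V$ of density at most $\theta$ contains an $\eta$-rich set.
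\end{lemma}

\begin{proof}
Let $f_r(v)$ be the density of $D$ in the fibre $\{s_1=v\}$ of $\rho_r$. Call $v\in\F_{q_r}$ \emph{bad} if $v=0$ or $f_r(v)>\eta/2$, and let $\beta_r$ be the proportion of bad values. The registers are independent, so Bessel's inequality gives $\sum_r\operatorname{Var}f_r\le\theta$. If $\theta\le\eta/4$, then Chebyshev's inequality gives
$$\sum_r\beta_r\le16\theta/\eta^2+2/p,$$
which we may assume is at most $\eta/200$.

Let $X_0$ consist of the $x\notin D$ having no bad value in any slot of any register. By a \emph{good set} we mean $V$ or the fibre of a value which is not bad. On a good set, every slot other than the one being fixed is uniform. Hence $X_0$ has density at least $1-\eta/2-100\sum_r\beta_r\ge1-\eta$ in every good set.

For $Y\subset X_0$, let $U(Y)$ be the set of $x\in X_0$ for which some instance of \eqref{rich} fails with $Y$ in place of $X$. We claim that if $Y$ has density at least $1-2\eta$ in every good set, then $U(Y)$ has density at most $\eta$ in every good set. Granting this, put $X_{i+1}:=X_0\setminus U(X_i)$. As $U$ reverses inclusions, the $X_i$ decrease. By the claim they all have density at least $1-2\eta$ in every good set. They stabilise at a set $X=X_0\setminus U(X)$, which is $\eta$-rich.

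To prove the claim, draw $x$ uniformly from a good set. Fix a link, a class $c$, and one of the $101$ ways of choosing $F$. Condition on $\rho'(x)$, which determines $F$. We may assume that $F$ is good, as otherwise $x\notin X_0$. Then $Y$ has density at least $1-2\eta N\ge0.8$ in $F\cap V_c$. The vectors $u_i$ in $\rho_0$ and $\rho$ are still uniform and independent, both for $x$ and for a random $w\in F\cap V_c$. By Lemma \ref{lindsey} and Chebyshev's inequality,
$$\Prob_x\big(\E_w\Phi_0(x,w)\I_Y(w)<0.7\big)\le100p^{-28},$$
and this probability is zero if the host is trivial. Conditioning on $\rho_0(x)$ as well, we obtain in the same way, for each $j$,
$$\Prob_x\big(|\E_w(\Phi_1(x,w)-1)\Phi_0(x,w)\I_Y(w)|>0.1\big)\le100p^2q^{-24}.$$
Outside these events \eqref{rich} holds. Summing over all choices, $U(Y)$ has density at most $10100N(p^{-27}+k\sum_rq_r^{-19})$, which is at most $\eta$ for large $p$.
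\end{proof}

\begin{lemma}[Connecting equal slots]\label{path}
Let $X$ be rich for a link, and let $x,y\in X$ satisfy $s'_a(x)=s'_b(y)=v$. For all $j\in\F_q^3$ and $c,c'\in[N]$ there are $z\in X\cap V_c$ and $z'\in X\cap V_{c'}$ with $s'_1(z)=s'_1(z')=v$, such that $(x,z)$, $(z,z')$ and $(z',y)$ all lie in $\Gamma$ and have address $j$.
\end{lemma}

\begin{proof}
Let $F=\{s'_1=v\}$, and draw $z\in F\cap V_c$ and $z'\in F\cap V_{c'}$ independently. Put $f(z)=(\Phi_0\Phi_1)(x,z)\I_X(z)$ and $g(z')=(\Phi_0\Phi_1)(y,z')\I_X(z')$. These functions have means at least $1/2$ and are bounded by $pq^3$. We must show that
$$\E\, f(z)\,\Phi_0(z,z')\Phi_1(z,z')\,g(z')>0.$$
Condition on $\rho_0(z)$ and $\rho_0(z')$. By Lemma \ref{lindsey}, replacing $\Phi_1(z,z')$ by $1$ changes the expectation by at most $p(pq^3)^2q^{-12}\le q^{-3}$. Next, the vectors $u_i(x)$ are non-zero by (R1), so $\E_z\Phi_1(x,z)=1$ and $\E(f\mid\rho_0(z))\le p$. The same holds for $g$. Replacing $\Phi_0(z,z')$ by $1$ therefore costs at most $p^2p^{-14}$. What remains is $(\E f)(\E g)\ge1/4$.
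\end{proof}

For a given register, let $E_{ab}(x,y)$ be the statement $s_a(x)=s_b(y)$. The next lemma reduces arithmetic to statements of this form. Its proof uses the random self-reduction idea of Blum, Luby and Rubinfeld \cite{BLR}.

\begin{lemma}[Certifying an equation]\label{cert}
Let $Q$ be an integer polynomial of degree at most $4$ in the slots of vertex variables $x_1,\dots,x_l$. There are $\eta_Q>0$ and a finite conjunction $[Q]$ of statements $E_{ab}$, in these and some auxiliary variables, such that the following hold for every register.
\begin{itemize}
\item[(i)] Every assignment satisfying $[Q]$ satisfies $Q=0$.
\item[(ii)] If $X$ obeys (R1) with $\eta\le\eta_Q$, and $x_1,\dots,x_l\in X$ satisfy $Q=0$, then $[Q]$ can be satisfied with all auxiliary variables in $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $Q$ as a sum of monomials with coefficients $\pm1$. For each occurrence of a slot $s$ in a monomial, introduce a new field variable $r$ and substitute $(s+r)-r$ for $s$. Expanding gives
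$$Q=\sum_{\nu=1}^L\pm\, b_{\nu,1}\cdots b_{\nu,e_\nu},\qquad 0\le e_\nu\le4,$$
where each factor has the form $r$ or $s+r$, and the factors of any one term involve different variables $r$. Introduce one more variable $\sigma_0$, and let $\sigma_\nu$ be the sum of $\sigma_0$ and the first $\nu$ terms.

Each relation that we have introduced has the form ``output $=y_0+y_1\cdots y_e$'', and we call it a \emph{gate}. The gate producing $s+r$ has $(y_0,y_1)=(r,s)$. The gate for the $\nu$th term has $y_i=b_{\nu,i}$ for $i\ge1$. Its $y_0$ and its output are $\sigma_{\nu-1}$ and $\sigma_\nu$, in the order dictated by the sign. Give each gate an auxiliary vertex, whose slots are to hold the inputs and the output of that gate. Let $[Q]$ assert that any two slots which are to hold the same quantity are equal, and that $\sigma_L=\sigma_0$. Then (i) is clear.

For (ii), choose $\sigma_0$ and all the $r$ independently and uniformly. Then choose the vertex of each gate uniformly, subject to its values of $y_0,\dots,y_e$. This assignment satisfies $[Q]$. The vertex of a gate of the first kind is uniform in a fibre of some $x_i$, and that of a gate of the second kind is uniform in $V$. So each lies outside $X$ with probability at most $2\eta$, and the union bound finishes the proof.
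\end{proof}

\subsection{Rules and memory}

It is convenient to work with several relations at first. They will eventually be stored on different sets of classes, so only some of their values will be available.

A \emph{language} is a finite set of relation symbols of arity at least $2$. We always take $N$ larger than all the arities. A \emph{layout} assigns to each $l$-ary symbol $R$ a set $\Dom(R)$ of $l$-tuples of distinct classes, in such a way that:
\begin{itemize}
\item[(L1)] every $(l-1)$-tuple of distinct classes is an initial segment of a member of $\Dom(R)$;
\item[(L2)] for all binary symbols $R,R',R''$ and all classes $c,c'$, there are $c_1,c_2$ with $(c,c_1)\in\Dom(R)$, $(c_1,c_2)\in\Dom(R')$ and $(c_2,c')\in\Dom(R'')$.
\end{itemize}
An example is the \emph{full layout}, which allows all tuples of distinct classes. Given a layout and a host $\Gamma$, an \emph{atom} $R(x_1,\dots,x_l)$ is \emph{present} if its tuple of classes lies in $\Dom(R)$ and $(x_1,x_l)\in\Gamma$. A \emph{structure on $X$} gives a truth value to each present atom with entries in $X$. A \emph{total structure} gives a truth value to every atom on $V$.

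\begin{definition}[Rules]
A \emph{rule} has finitely many vertex variables. It consists of a \emph{guard}, which is a finite system of equations $Q=0$ as in Lemma \ref{cert}, and a \emph{body}, which is a Boolean combination of atoms. Fix a register in which to evaluate guards. A structure on $X$ \emph{obeys} the rule if the body is true under every assignment in $X$ which satisfies the guard and makes all atoms of the rule present. A total structure is a \emph{model} of the rule if the body is true under every assignment satisfying the guard. Assignments need not be injective.
\end{definition}

We write rules as implications, listing the guard among the premises. For a family $(R_{ab})_{a,b\in[100]}$ of binary symbols, the \emph{$R$-path} for $E_{ab}(x,y)$ is the premise
$$R_{a1}(x,z),\quad R_{11}(z,z'),\quad R_{1b}(z',y),$$
where $z,z'$ are new variables.

For the rest of this subsection fix a layout, a link $(\Gamma,\rho,\rho')$, and a set $X$ which is rich for this link. Guards are evaluated in $\rho$, and $m:=(q-1)/2$.

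\paragraph{Indexed symbols.}
We shall use symbols $R(\bar x;i)$ with $l\ge1$ vertex arguments $\bar x=(x_1,\dots,x_l)$ and an index $i\in\F_q^e$, where $1\le e\le3$. Such a symbol stands for an ordinary $(l+1)$-ary symbol $R$, together with the rule that $R(\bar x,w)\Leftrightarrow R(\bar x,w')$ whenever $\varphi(x_1,w)$ and $\varphi(x_1,w')$ agree in their first $e$ coordinates. To define a total structure we specify the values $R(\bar x;i)$, and set $R(\bar x,w):=R(\bar x;i)$ when $\varphi(x_1,w)$ begins with $i$.

Conversely, consider a structure on $X$ obeying this rule, and let $\bar x\in X^l$ have distinct classes. By (L1), and \eqref{rich} with $F=V$, for each $i$ there are at least
\begin{equation}\label{cell}
\omega|V|/(2Nq^e)
\end{equation}
vertices $w\in X$ for which $R(\bar x,w)$ is present and $\varphi(x_1,w)$ begins with $i$. We define $R(\bar x;i)$ to be the common value of these atoms.

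We may now write rules containing field variables. Indices may be polynomials of degree at most $2$ in these variables, and guards may include equations of degree at most $2$ in field variables and address coordinates. In particular we can express $i=m$ as $2i+1=0$, and a linear inequation such as $i\ne-1$ as $(i+1)i'=1$ with $i'$ new.

To translate such a rule into an ordinary one, replace each field variable by $\varphi^1(v,v')$ with $v,v'$ new. Replace each indexed atom $R(\bar x;i)$ by $R(\bar x,w)$ with $w$ new, adding the guard that $\varphi(x_1,w)$ begins with $i$. All guards then have degree at most $4$ in the slots. A model of the indexed rule is a model of its translation. By \eqref{rich}, every field element equals $\varphi^1(v,v')$ for some $v,v'\in X$. So a structure on $X$ which obeys the translation also obeys the indexed rule, where an indexed atom counts as present when its vertices have distinct classes.

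\paragraph{Error correction.}
To \emph{protect} an indexed symbol $R(\bar x;i)$ with $i\in\F_q$ is to add two new indexed symbols $H,C$ and the rules
\begin{align*}
&H(\bar x;0,\xi,0),\\
i\ne-1,\ H(\bar x;i,\xi,v),\ \neg R(\bar x;i)\ \Longrightarrow\ &H(\bar x;i+1,\xi,v\xi),\\
i\ne-1,\ H(\bar x;i,\xi,v),\ R(\bar x;i)\ \Longrightarrow\ &H(\bar x;i+1,\xi,v\xi+1),\\
H(\bar x;m,\xi,v),\ v+\zeta=\sigma^2\ \Longrightarrow\ &C(\bar x;\xi,\zeta).
\end{align*}
These rules evaluate a Reed--Solomon code by Horner's method. Given the values of $R$ in a total structure $\M$, regarded as $0$ or $1$, put $f_i(\xi):=\sum_{i'<i}R(\bar x;i')\xi^{i-1-i'}$. We declare $H(\bar x;i,\xi,v)$ true exactly when $v=f_i(\xi)$, and $C(\bar x;\xi,\zeta)$ true exactly when $f_m(\xi)+\zeta$ is a square (possibly zero). This gives a model of the four rules. Set
$$\kappa:=1/(20N).$$

\begin{lemma}[Protected memory is rigid]\label{protect}
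Let $\M'$ be a structure on $X$ obeying these rules, and let $\bar x\in X^l$ have distinct classes. If $\M'$ and $\M$ differ on $R(\bar x;i)$ for some $0\le i<m$, then they differ on at least $\kappa\omega|V|$ present atoms $C(\bar x,w)$.
\end{lemma}

\begin{proof}
Define $f'_i$ from $\M'$ in the same way. By induction on $i$, all the $H(\bar x;i,\xi,f'_i(\xi))$ are true in $\M'$. Hence so is $C(\bar x;\xi,\zeta)$ whenever $f'_m(\xi)+\zeta$ is a square. The polynomials $f_m$ and $f'_m$ are distinct and have degree less than $m$, so they differ at more than $q/2$ points $\xi$.

For $v\ne v'$, the Legendre symbol satisfies $\sum_\zeta\big(\frac{(v+\zeta)(v'+\zeta)}q\big)=-1$. It follows that at least $(q-3)/4\ge q/5$ values of $\zeta$ make $v'+\zeta$ a square and $v+\zeta$ a non-square. Thus the structures differ on $C(\bar x;\xi,\zeta)$ for at least $q^2/10$ indices. Now apply \eqref{cell}.
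\end{proof}

\subsection{Amplifiers}

For $B\subset V^l$, let $\pi_\omega B$ be the set of $\bar x\in V^{l-1}$ such that $(\bar x,w)\in B$ for at least $\kappa\omega|V|$ vertices $w$. Write $\pi:=\pi_1$. The operation $\pi_\omega$ preserves inclusions, and multiplies densities by at most $1/(\kappa\omega)$.

\begin{definition}[Amplifiers]
An \emph{amplifier of order $k$} consists of a language of arity at most $k$ containing binary \emph{output} symbols $(O_{ab})_{a,b\in[100]}$, a finite set of rules, a constant $\eta_k>0$, and a \emph{chain} for each prime $q\ge100$. The chain is a sequence of at least two primes, each at least twice its predecessor, starting at $q$ and ending at a prime $g_k(q)$.

We require the following. Suppose that the primes of consecutive registers $\rho,\dots,\rho'$ of an arena form a chain, and $\rho\ne\rho_0$. Then there are a model $\M$ of the rules, with guards evaluated in $\rho$, and a collection of \emph{inner links} with trivial host among these registers, such that:
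\begin{itemize}
\item[(A1)] The truth values in $\M$ depend only on the registers of the vertices, and $O_{ab}(x,y)$ is true exactly when $s'_a(x)=s'_b(y)$. Each register is the source of at most $k-2$ inner links.
\item[(A2)] Take any layout and any host $\Gamma$, and let $X$ be $\eta_k$-rich for $(\Gamma,\rho,\rho')$ and the inner links. Let $\M'$ be a structure on $X$ obeying the rules. Let $B\subset X^k$ be the set of tuples carrying a present $k$-ary atom on which $\M'$ and $\M$ differ. If $X\cap\pi^{k-2}\pi_\omega B=\emptyset$, then every present output atom on $X$ which is true in $\M$ is true in $\M'$.
\end{itemize}
\end{definition}

\begin{proposition}\label{amp}
For each $k\ge2$ there is an amplifier of order $k$ with
$$\lfloor g_k(q)/4\rfloor\ge\Ack_{k-1}(\lfloor q/4\rfloor).$$
\end{proposition}

\begin{proof}
\emph{The case $k=2$.} With $m=(q-1)/2$, the chain is $q,q'$, where $q'$ is a prime with $2^{m-1}<q'\le2^m$. This has the required growth. There are no inner links. Besides the outputs, we use protected indexed symbols $M_a(x;i)$ and binary symbols $A_{ab}$.

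In the model, $M_a(x;i)$ is the $i$th binary digit of $s'_a(x)$, counting from $0$. The atom $A_{ab}(x,y)$ says that $s'_a(x)$ and $s'_b(y)$ agree in all digits numbered less than $\varphi^1(x,y)$. Let $\mathrm{Path}(i)$ denote the $A$-path for $E_{ab}(x,y)$, together with the guard that its three pairs have $\varphi^1=i$. For all $a,b$ we impose
\begin{align*}
\varphi^1(x,y)=0\ &\Longrightarrow\ A_{ab}(x,y),\\
\mathrm{Path}(i),\ \ \varphi^1(x,y)=i+1,\ \ \big(M_a(x;i)\Leftrightarrow M_b(y;i)\big)\ &\Longrightarrow\ A_{ab}(x,y),\\
\mathrm{Path}(m)\ &\Longrightarrow\ O_{ab}(x,y).
\end{align*}
These hold in the model. (When $i=q-1$, the conclusion of the second rule is trivially true.)

In the situation of (A2), Lemma \ref{protect} shows that $\M'$ and $\M$ agree on $M_a(x;i)$ for all $x\in X$ and $i<m$. We claim that, for $0\le i\le m$, every present atom $A_{ab}(x,y)$ on $X$ with $s'_a(x)=s'_b(y)$ and $\varphi^1(x,y)=i$ is true in $\M'$. For $i=0$ this is the first rule. If the claim holds for $i$, then by (L2) and Lemma \ref{path}, any $x,y\in X$ with $s'_a(x)=s'_b(y)$ satisfy $\mathrm{Path}(i)$ in $\M'$ for some $z,z'\in X$, with all three atoms present. For $i<m$, the second rule now gives the claim for $i+1$. For $i=m$, the third rule gives (A2).

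\medskip
\emph{From $k$ to $k+1$.} The new chain is formed by joining $m=(q-1)/2$ old chains end to end. Thus $g_{k+1}(q)=g_k^{(m)}(q)$, and
$$\lfloor g_{k+1}(q)/4\rfloor\ge\Ack_{k-1}^{(m)}(1)=\Ack_k(m)\ge\Ack_k(\lfloor q/4\rfloor).$$
Let $\rho=\rho^0,\rho^1,\dots,\rho^m=\rho'$ be the registers at the ends of the old chains. Let $\M_i$ be the old model on the chain from $\rho^i$ to $\rho^{i+1}$. The new inner links are the links $(V^2,\rho^i,\rho^{i+1})$ and the inner links of all the old chains.

For each old symbol $R$ take an indexed symbol $R(\bar x;i)$, and protect it if $R$ has arity $k$. In the model, $R(\bar x;i)$ has the value of $R(\bar x)$ in $\M_i$ if $i<m$, and is false otherwise. Add new outputs $O^+_{ab}$, defined as in (A1). Each old rule gives two new ones.
\begin{itemize}
\item[(1)] Keep the guard, and give every atom the index $0$.
\item[(2)] Give every atom the index $i+1$. Replace each equation $Q=0$ of the guard by $[Q]$, and add the trivial premise $E_{11}(x,x)$. Replace every statement $E_{ab}$ by the corresponding $O$-path, with index $i$ on its atoms. Finally, add the guard $i+1\ne m$.
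\end{itemize}
We also impose, for all $a,b$:
\begin{itemize}
\item[(3)] The $O$-path for $E_{ab}(x,y)$ with index $m-1$ implies $O^+_{ab}(x,y)$.
\end{itemize}
The model clearly satisfies (1) and (3). In (2), the premises force $0\le i<m-1$, and they imply the old guard in the register $\rho^{i+1}$ by (A1) and Lemma \ref{cert}(i). The conclusion then holds because $\M_{i+1}$ is a model.

Let $\eta_{k+1}$ be the minimum of $\eta_k$ and the finitely many relevant $\eta_Q$. Suppose that we are in the situation of (A2) for order $k+1$. For $i<m$, the values $R(\bar x;i)$ in $\M'$ form a structure $\M'_i$ on $X$ in the old language, with the full layout and the trivial host. Let $B_i$ be the set of $k$-tuples on which it differs from $\M_i$. Lemma \ref{protect} gives $B_i\subset\pi_\omega B$, so
$$X\cap\pi^{k-1}B_i=\emptyset\qquad\text{for every }i<m.$$

By (1), $\M'_0$ obeys the old rules. Suppose that $\M'_i$ does so, with guards in $\rho^i$. By (A2) for order $k$, its present output atoms are true whenever they are true in $\M_i$. By Lemma \ref{path}, every true statement $E_{ab}(x,y)$ about $\rho^{i+1}$ with $x,y\in X$ then has a present $O$-path which is true in $\M'_i$. If $i+1<m$, then Lemma \ref{cert}(ii) and (2) show that $\M'_{i+1}$ obeys the old rules, with guards in $\rho^{i+1}$. If $i+1=m$, then (3) gives the conclusion of (A2).
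\end{proof}

\subsection{A robustly inconsistent system of rules}

We next run $p-1$ amplifiers in succession, each on its own host, and remove the guards. Note that with the trivial host, structures and unguarded rules make sense on any set whose elements have classes. A \emph{collision} is a pair of vertices of an arena which have different classes and have the same first slot in the last register.

\begin{proposition}\label{robust}
For each $k\ge2$ there are a language of arity at most $k$, a finite set of unguarded rules, an integer $N$, a layout and a constant $\theta'>0$ with the following properties. No set of vertices is the set of entries of more than one present atom. Moreover, for every large prime $p$ there are primes $p=q_0,\dots,q_S$ with $q_S\ge\Ack_k(p-1)$, and a structure $\M^*$ on the corresponding arena, with the trivial host and independent of the coordinate in $[n]$, such that:
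\begin{itemize}
\item[(i)] every assignment violating a rule in $\M^*$ contains a collision;
\item[(ii)] if $D_0\subset V$ has density at most $\theta'$, and a structure $\M'$ on $V\setminus D_0$ differs from $\M^*$ on at most $\theta'|V|^l/p$ tuples of each length $l$, then $\M'$ violates a rule.
\end{itemize}
\end{proposition}

\begin{proof}
Take the amplifier of order $k$ from Proposition \ref{amp}. Choose a prime $q_1\in[2p,4p]$, and continue with $p-1$ chains joined end to end. Then $q_S\ge\Ack_{k-1}^{(p-1)}(1)=\Ack_k(p-1)$. Let $\rho^1=\rho_1,\rho^2,\dots,\rho^p=\rho_S$ be the registers at the ends of the chains, and let $\M_t$ be the model on the chain from $\rho^t$ to $\rho^{t+1}$. We use the links $(\Gamma_t,\rho^t,\rho^{t+1})$ for $1\le t<p$, together with all inner links. This collection satisfies the hypothesis of Lemma \ref{core}.

Add binary symbols $I^0_{ab}$, $I^1_{ab}$ and $Z$ to the language. For each set of $l$ classes, choose independently a random ordering and a random symbol $R$ of arity $l$ (if there is one), and put the resulting tuple in $\Dom(R)$. Each of the $N^{O(1)}$ requirements in (L1) and (L2) fails with probability $e^{-\Omega(N)}$. So for a large $N$, depending only on $k$, we obtain a layout of the required kind.

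In $\M^*$, the atom $I^r_{ab}(x,y)$ says that $E_{ab}(x,y)$ holds in $\rho_r$, and $Z(v,v')$ says that $\tau(v,v')\notin\{0,1\}$. An amplifier atom $R(x_1,\dots,x_l)$ takes its value from $\M_t$, where $t=\tau(x_1,x_l)$, and is false if $t=0$. We call $\tau(x_1,x_l)$ the \emph{time} of the atom.

We first write rules whose guards refer to $\rho_0$. Take a rule of the amplifier, and replace each equation $Q=0$ of its guard by $[Q]$. From the result we form two rules.
\begin{itemize}
\item[(T1)] Require the atoms of the body to have time $1$, and replace each $E_{ab}$ by its $I^1$-path.
\item[(T2)] Add the premise $Z(v,v')$ with $v,v'$ new. Require the atoms of the old body to have time $\tau(v,v')$. Replace each $E_{ab}$ by its $O$-path, whose atoms are required to have time $\tau(v,v')-1$.
\end{itemize}
We add one further rule.
\begin{itemize}
\item[(T3)] If $\tau(x,y)=-1$, then $O_{11}(x,y)$ is false.
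\end{itemize}
Now replace each guard equation $Q=0$ in (T1)--(T3) by $[Q]$, and each resulting $E_{ab}$ by its $I^0$-path. This gives finitely many unguarded rules, independent of $p$.

By Lemma \ref{cert}(i) and (A1), $\M^*$ obeys the rules arising from (T1) and (T2). A violation of the rule arising from (T3) contains a present true atom $O_{11}(x,y)$ of time $p-1$, and then $x,y$ is a collision. This proves (i).

For (ii), fix $\eta\le\min(\eta_k,1/(10N))$ below all the relevant $\eta_Q$, and take $\theta$ from Lemma \ref{core}. Let $B_l$ be the set of $l$-tuples on which $\M'$ and $\M^*$ differ. Let $D$ consist of $D_0$, the set $\pi^{k-2}\pi_{1/p}B_k$, and the vertices lying in at least $\kappa|V|/(4p)$ pairs of $B_2$. Its density is at most $\theta'(1+\kappa^{1-k}+8/\kappa)$, which is at most $\theta$ for a suitable $\theta'$. Let $X\subset V\setminus D$ be $\eta$-rich, and suppose that $\M'$ obeys all the rules.

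Let $x,y\in X$ satisfy $E_{ab}(x,y)$ in $\rho_r$, where $r\in\{0,1\}$. By (R1), the corresponding fibre contains at least $|V|/(5pN)$ vertices of $X$ in each class. Each vertex of $X$ lies in fewer than $|V|/(80pN)$ pairs of $B_2$. Using (L2), and choosing first $z$ and then $z'$ in this fibre, we find a present $I^r$-path in $X$ which avoids $B_2$ and so is true in $\M'$.

The case $r=0$ and Lemma \ref{cert}(ii) show that the restriction of $\M'$ to $X$ obeys the guarded rules (T1)--(T3). Also, for $2\le t<p$ and $v\in X$, (L1) and \eqref{rich} give at least $|V|/(2pN)$ vertices $v'\in X$ with $\tau(v,v')=t$ and $Z(v,v')$ present. At least one of these atoms is true in $\M'$.

Let $\M'_t$ be the structure on $X$, with host $\Gamma_t$, formed by the amplifier atoms of $\M'$ of time $t$. Its $k$-ary atoms differ from those of $\M_t$ only on $B_k$. By (T1), the case $r=1$ above and Lemma \ref{cert}(ii), $\M'_1$ obeys the amplifier rules.

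Suppose that $\M'_t$ obeys them. By (A2), (L2) and Lemma \ref{path}, every true statement $E_{ab}(x,y)$ about $\rho^{t+1}$ with $x,y\in X$ has a present $O$-path which is true in $\M'_t$. If $t<p-1$, then (T2) and Lemma \ref{cert}(ii) show that $\M'_{t+1}$ obeys the amplifier rules. When we reach $t=p-1$, the path for $E_{11}(x,x)$, with any $x\in X$, contradicts (T3).
\end{proof}

\subsection{Passing to uniform hypergraphs}

\begin{proof}[Proof of Theorem \ref{lower}]
Take the objects of Proposition \ref{robust}, and let $r$ bound the number of variables in a rule. Implied constants depend only on $k$. Let $c_0>0$ be a small constant, and choose a prime $p\in[c_0/(2\eps),c_0/\eps]$. We shall construct $\calF$, independent of $p$, and a $k$-graph $G$ on $O(|V|)$ vertices including those of $V$, such that:
\begin{itemize}
\item[($\alpha$)] every induced copy in $G$ of a member of $\calF$ contains a collision;
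\item[($\beta$)] every $G'$ with $\dist(G,G')\le\eps$ contains an induced member of $\calF$.
\end{itemize}
By ($\alpha$) we have $t(F,G)=O(1/q_S)$ for $F\in\calF$. Since $q_S\ge\Ack_k(p-1)$ and $n$ is arbitrary, this gives (a).

\medskip
\emph{The case $k\ge3$.} Put $L=2N+k+1$, and add new sets $W_1,\dots,W_L$ of size $|V|$. Call a subset of their union \emph{transversal} if it meets each $W_i$ at most once. The edges of $G$ are:
\begin{itemize}
\item the transversal $k$-sets;
\item the sets $\{x\}\cup T$, where $x\in V$ and $T\subset W_1\cup\dots\cup W_{k+c(x)}$ is a transversal $(k-1)$-set;
\item the sets $e\cup T$, where $e$ is the set of entries of a true present atom of $\M^*$ and $T$ is a transversal $(k-|e|)$-set.
\end{itemize}
In any $k$-graph, a clique $J$ on $L$ vertices \emph{decodes} a structure as follows. A vertex $x\notin J$ has class $c\in[N]$ if it forms an edge with exactly $\binom{k+c}{k-1}$ subsets of $J$. Vertices with no class are discarded. A present atom with set of entries $e$ is true if $e\cup T$ is an edge for some $T\subset J$. Let $\calF$ consist of the $k$-graphs on at most $L+r$ vertices in which some $L$-clique decodes a structure violating a rule.

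An $L$-clique of $G$ meets each class and each $W_i$ at most once. So it has at least $N+k+1$ vertices outside $V$, one of which lies in a $W_i$ with $i>N+k$. By the description of the edges of the second kind, the clique has no vertex in $V$. It is therefore a transversal, and decodes exactly $\M^*$. (The remaining vertices of the $W_i$ form $\binom{L-1}{k-1}$ edges with it, and so have no class.) This gives ($\alpha$).

Now let $\dist(G,G')\le\eps$, and choose a transversal $J$ of size $L$ at random. It is a clique of $G'$ with probability $1-O(\eps)$. For $1\le l\le k$, the expected number of $l$-sets $e\subset V$ for which some $e\cup T$ with $T\subset J$ has been edited is $O(\eps|V|^l)$. If $c_0$ is small, Markov's inequality gives a clique $J$ to which Proposition \ref{robust}(ii) applies. Here $D_0$ is the exceptional set for $l=1$, and $\M'$ is the structure decoded from $G'$ on $V\setminus D_0$. This gives ($\beta$).

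\medskip
\emph{The case $k=2$.} A graph whose vertices have classes defines a structure, in which a present atom is true when its entries are adjacent. List as $F_1,\dots,F_s$ all such graphs on at most $r$ vertices which violate a rule, allowing edges within classes. Put $L=sN+N+\sum_i|V(F_i)|+2$. Form $H$ from the disjoint union of the $F_i$ and a clique of \emph{anchors} $a_1,\dots,a_L$, by joining each vertex of class $c$ in $F_i$ to $a_1,\dots,a_{(i-1)N+c}$. Let $\calF=\{H\}$.

To form $G$, start with the graph of true present atoms of $\M^*$. For each $i$ add a separate \emph{gadget}, obtained from $H-F_i$ by blowing up each vertex to an independent set of size $|V|$. Join each $x\in V$ to the first $(i-1)N+c(x)$ anchor parts of the $i$th gadget.

An $L$-clique of $G$ has at most $N$ vertices in $V$, and its other vertices lie in a single gadget, say the $i$th. It therefore meets an anchor part of index greater than $sN$, and so consists of one vertex from each anchor part of that gadget. For $c\in[N]$, the vertices with exactly $(i-1)N+c$ neighbours in this clique are those of $V_c$. Thus an induced copy of $H$ embeds some $F_i$ in $V$ with the correct classes, and ($\alpha$) follows.

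Given $G'$, choose a random vertex from every part of every gadget. Let $D_0$ be the set of $x\in V$ forming an edited pair with a chosen vertex. For some choice, no pair of chosen vertices is edited and $D_0$ has density $O(\eps)$. By Proposition \ref{robust}(ii), the restriction of $G'$ to $V\setminus D_0$ contains some $F_i$, with the correct classes. The chosen vertices of the $i$th gadget complete it to an induced copy of $H$. This gives ($\beta$).

\medskip
\emph{Proof of (b).} We compare $G$ with a blow-up of a sample, in the manner of Alon and Shapira \cite{AS1}. In both cases $G$ is the $n$-fold blow-up of the $k$-graph $G_0$ obtained for $n=1$. Let $M=\lfloor q_S^{1/3}\rfloor$, and take $n\ge M$. The first random input is $G$ with its vertices randomly relabelled.

For the second, draw $M$ independent uniform vertices of $G_0$. Send each vertex of $G$ independently to a random one of these $M$ draws, and pull back the edges of $G_0$. With probability at least $1-M^2/q_S$ the draws contain no collision. In that case the input is an induced sub-hypergraph, without collisions, of a blow-up of $G_0$. It is then induced $\calF$-free by ($\alpha$).

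An algorithm making $b$ queries touches at most $kb$ vertices, and its answers are determined by their images in $G_0$. For both inputs these images are exchangeable, and the images of any $kb$ vertices are within $(kb)^2/M$ of being independent and uniform. The two acceptance probabilities therefore differ by at most $2(kb)^2/M$. Hence $b=\Omega(q_S^{1/6})$, which gives (b) after decreasing $c$.
\end{proof}

\section{Proofs of the positive results}\label{pos}

We now prove Theorem \ref{upper}. The regularisation iterates the weak regularity lemma of Frieze and Kannan \cite{FK}, in the spirit of \cite{Tao}, with an entropy potential as in \cite{Fox}. The random rule of Section \ref{rulesec} is a finitary version of the non-exchangeable repair map of \cite{AT}. The bound comes from making every step outside the entropy iteration cost only boundedly many exponentials.

We may assume $h\ge2k$, and it suffices to achieve $\dist(G,G')=O(\eps)$. Implied constants depend on $K$ and $h$. A function of $M$ is called \emph{elementary} if it is at most $\Ack_1^{(O(1))}(M)$.

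\subsection{Coarse and fine colourings}

A \emph{$j$-colouring} is a map from $V^j$ to a finite set; no symmetry is imposed. If $x$ is a tuple indexed by an ordered set and $e$ is a set of indices, then $x_e$ is the corresponding subtuple, with indices in increasing order. Let $\partial e$ be the list of subsets of $e$ of size $|e|-1$, in lexicographic order. A $(j-1)$-colouring $\chi$ gives a $j$-colouring $\partial\chi(x):=(\chi(x_f))_{f\in\partial[j]}$. The cut norm $\|\cdot\|_\square$ is defined in Appendix \ref{tools}.

Put $\Sigma:=K^{([k])}\cup\{\bot\}$. Let $\chi_k=\psi_k:V^k\to\Sigma$ send a tuple of distinct vertices to the hypergraph it induces in $G$, and send all other tuples to $\bot$.

For an integer $M\ge\max(1/\eps,|\Sigma|,h)$, let $R_1$ be the Ramsey number which guarantees a monochromatic $M$-set in any colouring of $k$-sets with $M^{M^{2^k+k}}$ colours. Put
$$R_2:=2MR_1^22^{R_1^M},\qquad R:=MR_2,\qquad \gamma:=M^{-2},\qquad \delta:=\frac1{10R^hM^{2^{h+2}}}.$$
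By Lemma \ref{ramsey}, $1/\delta$ is elementary in $M$.

\begin{proposition}[Regularisation]\label{reg}
For some such $M\le\Ack_k(O(1/\eps))$, there are $j$-colourings $\chi_j$ with at most $M$ colours, and refinements $\psi_j$ of them, for $1\le j<k$, with the following properties. Let $M_j$ be the number of colours of $\psi_j$. Then for $2\le j\le k$ and every colour $b$,
\begin{equation}\label{cut}
\big\|\I[\psi_j=b]-\Prob(\psi_j=b\mid\partial\psi_{j-1})\big\|_\square\le\eta_j:=\delta(2MM_j)^{-2^h},
\end{equation}
\begin{equation}\label{gap}
\Ent(\chi_j\mid\partial\chi_{j-1})-\Ent(\chi_j\mid\partial\psi_{j-1})\le
\begin{cases}\eps&\text{if }j=k,\\ \eps^2&\text{if }j<k.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
Start with constant colourings $\chi_1,\dots,\chi_{k-1}$ and the least admissible $M$. Given the $\chi_j$ and $M$, use Lemma \ref{weak} to construct $\psi_{k-1},\dots,\psi_1$ in turn so that \eqref{cut} holds. All the $M_j$ are at most $f(M)$, for some increasing elementary function with $f(M)\ge M$. If \eqref{gap} fails for some $j$, replace $\chi_{j-1}$ by $\psi_{j-1}$, replace $M$ by $f(M)$, and repeat. Call this a step of \emph{type} $j$.

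A step of type $j$ lowers $\Ent(\chi_j\mid\partial\chi_{j-1})$ by more than the right-hand side of \eqref{gap}, and steps of smaller type leave this entropy unchanged. We claim that for $j<k$, a run of consecutive steps of types at most $j$ takes $M$ to at most $\Ack_j^{(O(1))}(M)$. For $j=1$ the run is empty. For $j\ge2$ it has at most $\eps^{-2}\log M\le M^3$ steps of type $j$, so by induction it takes $M$ to at most
$$\Ack_{j-1}^{(O(M^3))}(M)\le\Ack_j(O(M^3))\le\Ack_j^{(O(1))}(M).$$
Finally, there are at most $\eps^{-1}\log|\Sigma|$ steps of type $k$. So the process stops, with $M\le\Ack_{k-1}^{(O(1/\eps))}(O(1/\eps))\le\Ack_k(O(1/\eps))$.
\end{proof}

Fix these colourings. We call the values of the $\psi_j$ \emph{fine} colours and those of the $\chi_j$ \emph{coarse} colours. A bar denotes passage from fine to coarse colours.

Let $p_j(\cdot\mid\beta)$ be the law of $\psi_j$ given $\partial\psi_{j-1}=\beta$. Let $\bar p_j(\cdot\mid\alpha)$ be the law of $\chi_j$ given $\partial\chi_{j-1}=\alpha$. These laws are chosen arbitrarily when the condition has probability zero, and for $j=1$ there is no condition. For a coarse colour $a$ we write $p_j(a\mid\beta):=\sum_{\bar b=a}p_j(b\mid\beta)$.

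On any ordered index set, generate random fine colours $Y_e$ for $1\le|e|\le k$, in order of increasing size, by drawing $Y_e$ from $p_{|e|}(\cdot\mid Y_{\partial e})$ with fresh randomness.

\begin{lemma}[Counting]\label{count}
Let $x\in V^h$ be uniform. For each $1\le j\le k$, the arrays $(Y_e)$ and $(\psi_j(x_e))$, indexed by the $j$-subsets of $[h]$, have laws within $\delta$ of each other.
\end{lemma}

\begin{proof}
For $j=1$ the laws agree. For $j\ge2$ and any array $(b_e)$, we have
$$\Big|\E\prod_e\I[\psi_j(x_e)=b_e]-\E\prod_ep_j(b_e\mid\partial\psi_{j-1}(x_e))\Big|\le2^h\eta_j.$$
To see this, replace the factors one at a time. When the coordinates outside $e$ are fixed, every other factor depends on a proper subtuple of $x_e$, so \eqref{cut} applies. The sum of these errors over the at most $M_j^{2^h}$ arrays is at most $\delta/k$. Applying a common kernel does not increase total variation, so the lemma follows by induction on $j$.
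\end{proof}

\subsection{A random repair rule}\label{rulesec}

Order $[M]\times[R_2]$ lexicographically. An \emph{input} on an ordered set $I$ is an array $a=(a_f)$, where $f$ ranges over the non-empty subsets of $I$ of size at most $k$, and $a_f$ is a colour of $\chi_{|f|}$. We identify ordered sets of equal size. Each tuple $x$ of vertices gives an input $a(x):=(\chi_{|f|}(x_f))_f$.

For each $e\subset[M]\times[R_2]$ of size $1\le j\le k$ and each input $a$ on $e$, we draw a fine colour $Z_e(a)$. This is done in order of increasing size, with fresh randomness each time. Let $\beta=(Z_f(a|_f))_{f\in\partial e}$. If $p_j(a_e\mid\beta)\ge\gamma$, draw from $p_j(\cdot\mid\beta)$ conditioned on having coarse colour $a_e$. Otherwise draw from $p_j(\cdot\mid\beta)$.

Call an array of elements of $\Sigma$, indexed by the $k$-subsets of $[h]$, \emph{rare} if $(\chi_k(x_e))_e$ equals it with probability less than $\delta$, for uniform $x\in V^h$.

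\begin{lemma}[The rule produces no rare array]\label{norare}
With probability at least $4/5$, there is no $h$-set $I\subset[M]\times[R_2]$ and input $a$ on $I$ for which $(Z_e(a|_e))_{e\in\binom Ik}$ is rare.
\end{lemma}

\begin{proof}
For fixed $I$ and $a$, the joint law of the $Z_e(a|_e)$ with $e\subset I$ is pointwise at most $\gamma^{-2^h}$ times that of the $Y_e$. By Lemma \ref{count}, the top level of $Y$ is rare with probability at most $(|\Sigma|^{2^h}+1)\delta\le2M^{2^h}\delta$. There are at most $R^hM^{2^h}$ choices of $(I,a)$, so the total probability is at most $2R^hM^{2^{h+2}}\delta=1/5$.
\end{proof}

\begin{lemma}[The rule seldom changes a colour]\label{error}
Fix a $k$-set $e\subset[M]\times[R_2]$, and let $x\in V^k$ be uniform and independent of the rule. Then $\Prob\big(Z_e(a(x))\ne\chi_k(x)\big)=O(\eps)$.
\end{lemma}

\begin{proof}
Identify $e$ with $[k]$, and write $a=a(x)$ and $Z_f=Z_f(a|_f)$. List the non-empty subsets of $[k]$ in order of increasing size, and let $a_{<f}$ be the list of coarse colours of the sets preceding $f$. None of these sets contains $f$. Hence \eqref{cut} gives, with $j=|f|$,
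\begin{equation}\label{indep}
\sum_{\alpha,\sigma}\Big|\E\,\I[a_{<f}=\alpha]\Big(\I[a_f=\sigma]-p_j(\sigma\mid\partial\psi_{j-1}(x_f))\Big)\Big|\le M^{2^k}M_j\eta_j\le\eps.
\end{equation}
For $j<k$, \eqref{gap} and Pinsker's inequality give
\begin{equation}\label{pinsker}
\E\sum_\sigma\big|p_j(\sigma\mid\partial\psi_{j-1}(x_f))-\bar p_j(\sigma\mid a_{\partial f})\big|\le\sqrt2\,\eps.
\end{equation}
For $j=1$ both left-hand sides vanish.

We claim that $(a_f,Z_f)_{f\subsetneq[k]}$ and $(\bar Y_f,Y_f)_{f\subsetneq[k]}$ have laws within $O(\eps)$. Suppose this holds for the two histories preceding $f$. In the first process, the law of $a_f$ given the history is its law given $a_{<f}$. By \eqref{indep} and \eqref{pinsker}, this is on average within $O(\eps)$ of $\bar p_j(\cdot\mid a_{\partial f})$. In the second process, the law of $\bar Y_f$ given the history is on average within $O(\eps)$ of $\bar p_j(\cdot\mid\bar Y_{\partial f})$, by \eqref{pinsker} and Lemma \ref{count}. So the laws stay within $O(\eps)$ when the coarse colour of $f$ is appended. The fine colour is then drawn by the same kernel in both processes, except when $p_j(\bar Y_f\mid Y_{\partial f})<\gamma$. That event has probability at most $M\gamma\le\eps$, and the claim follows by induction.

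Put $\beta=\partial\psi_{k-1}(x)$ and $\beta'=Z_{\partial[k]}$. By the claim and Lemma \ref{count}, their laws are within $O(\eps)$, and $\bar\beta=\bar\beta'$ with probability $1-O(\eps)$. Since $\psi_k=\chi_k$, the rule returns $\chi_k(x)$ unless $p_k(\chi_k(x)\mid\beta')<\gamma$. The law of $\beta'$ given $x$ depends only on $a_{<[k]}$. So by \eqref{indep}, the probability that we wish to bound is at most
\begin{equation}\label{last}
\eps+\E\sum_{\sigma\in\Sigma}p_k(\sigma\mid\beta)\,\I[p_k(\sigma\mid\beta')<\gamma].
\end{equation}
Define
$$\Delta(\beta):=\sum_\sigma\Big(\sqrt{p_k(\sigma\mid\beta)}-\sqrt{\bar p_k(\sigma\mid\bar\beta)}\Big)^2\le2.$$
By \eqref{gap} and \eqref{kl} we have $\E\Delta(\beta)\le\eps$, and hence $\E\Delta(\beta')=O(\eps)$. When $\bar\beta=\bar\beta'$, the triangle inequality for the square roots bounds the sum in \eqref{last} by $3(\Delta(\beta)+\Delta(\beta')+M\gamma)$. The sum is always at most $1$, so \eqref{last} is $O(\eps)$.
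\end{proof}

\subsection{Proof of Theorem \ref{upper}}

Note that $(h^2/\delta)^h$ is elementary in $M$, and so is at most $\Ack_k(O(1/\eps))$. If $|V|\le h^2/\delta$ we may therefore take $G'=G$, since any $F$ which occurs has density at least $|V|^{-h}$. Assume from now on that $|V|>h^2/\delta$.

Order $V$ arbitrarily and cut it into $M$ consecutive intervals of nearly equal size. For $\lambda\in[R_2]^M$, let $\operatorname{err}(\lambda)$ be $|V|^{-k}$ times the number of increasing tuples $x\in V^k$, with entries in distinct intervals $t_1<\dots<t_k$, such that
$$Z_{\{(t_1,\lambda_{t_1}),\dots,(t_k,\lambda_{t_k})\}}(a(x))\ne\chi_k(x).$$
The law of $Z_e(a)$ does not depend on the $k$-set $e$, so Lemma \ref{error} gives $\E\operatorname{err}(\lambda)=O(\eps)$. By Markov's inequality we can fix the rule so that the conclusion of Lemma \ref{norare} holds and $\operatorname{err}(\lambda)=O(\eps)$ for at least half of all $\lambda$. By Lemma \ref{box}, these $\lambda$ include a product of $M$ sets of size $R_1$. Identify each of these sets with $[R_1]$, preserving order.

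Colour each $k$-set $\{i_1<\dots<i_k\}\subset[R_1]$ by the list of maps
$$a\mapsto Z_{\{(t_1,i_1),\dots,(t_k,i_k)\}}(a),\qquad 1\le t_1\le\dots\le t_k\le M.$$
There are at most $M^{M^{2^k+k}}$ colours, so there is a monochromatic set $\{\lambda_1<\dots<\lambda_M\}$. Let $T_{t_1,\dots,t_k}$ be the common maps. For an increasing tuple $x\in V^k$ with entries in intervals $t_1\le\dots\le t_k$, put
$$\sigma(x):=T_{t_1,\dots,t_k}(a(x)).$$
We have $\operatorname{err}(\lambda)=O(\eps)$, and only an $O(1/M)$ fraction of tuples meet some interval twice. Hence $\sigma(x)=\chi_k(x)$ for all but an $O(\eps)$ fraction of the increasing tuples.

Now let $x_1<\dots<x_h$ lie in intervals $t_1\le\dots\le t_h$. The array $(\sigma(x_e))_e$ is the output of the rule on the set $I=\{(t_1,\lambda_1),\dots,(t_h,\lambda_h)\}$ with input $a(x)$, so it is not rare. A random $h$-tuple has a repeated entry with probability less than $\delta$. The array therefore consists of the restrictions of a single $F\in K^{([h])}$, and $t(F,G)\ge\delta$.

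Since $h\ge2k$, any two of the hypergraphs $\sigma(x)$ agree on their common vertices. So they are the restrictions of a hypergraph $G'\in K^{(V)}$, and $\dist(G,G')=O(\eps)$. We have shown that each $h$-vertex restriction of $G'$ has density at least $\delta$ in $G$. A smaller restriction extends to one on $h$ vertices, and so has the same property. \qed

\appendix

\section{Some standard tools}\label{tools}

\begin{lemma}[Lindsey's inequality]\label{lindsey}
Let $j\in\F_q^l$, and for $a,b\in(\F_q^{30})^l$ let $\Phi(a,b):=q^l\I[a_i\cdot b_i=j_i\text{ for all }i]$. The operator $g\mapsto\E_b(\Phi(\cdot,b)-1)g(b)$ has norm at most $q^{l-15}$ on $L^2$ of the uniform probability measure.
\end{lemma}

\begin{proof}
The kernel $\Phi-1$ is the sum, over non-zero $\xi\in\F_q^l$, of the kernels $\prod_i e_q(\xi_i(a_i\cdot b_i-j_i))$, where $e_q$ is a non-trivial additive character. By Plancherel's theorem, the $i$th tensor factor has norm $q^{-15}$ if $\xi_i\ne0$, and norm $1$ otherwise.
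\end{proof}

For a real function $f$ on $V^j$, the \emph{cut norm} $\|f\|_\square$ is the supremum of $|\E f(x)\prod_{e\in\partial[j]}g_e(x_e)|$ over functions $g_e:V^{j-1}\to[0,1]$. By multilinearity it is attained by indicator functions.

\begin{lemma}[Weak regularity, cf.\ \cite{FK}]\label{weak}
Let $\psi$ be a $j$-colouring and let $\eta>0$. Any $(j-1)$-colouring with $M$ colours has a refinement $\psi'$ with at most $M2^{j/\eta^2}$ colours such that $\|\I[\psi=b]-\Prob(\psi=b\mid\partial\psi')\|_\square\le\eta$ for all $b$.
\end{lemma}

\begin{proof}
While the conclusion fails, refine $\psi'$ by the $j$ sets which witness the failure. By Cauchy--Schwarz and Pythagoras, this increases $\sum_b\E\,\Prob(\psi=b\mid\partial\psi')^2$ by more than $\eta^2$. That sum is at most $1$.
\end{proof}

\begin{lemma}[Boxes, cf.\ \cite{Er}]\label{box}
If $n\ge2Ms^22^{s^M}$, then every subset of $[n]^M$ of density at least $1/2$ contains a product of $M$ sets of size $s$.
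\end{lemma}

\begin{proof}
Choose $s$ independent uniform points in each coordinate. By $M$ applications of Jensen's inequality, their product lies in the set with probability at least $2^{-s^M}$. The probability of a repeated point in some coordinate is at most $Ms^2/n$, which is smaller.
\end{proof}

\begin{lemma}[Erd\H os--Rado \cite{ER}]\label{ramsey}
For each $k$ there is $C_k$ such that every $r$-colouring of the $k$-subsets of a set of size $\Ack_1^{(C_k)}(r+s)$ has a monochromatic $s$-set.
\end{lemma}

Finally, let $D(\mu\|\nu)=\sum\mu\log(\mu/\nu)$ denote relative entropy. If $A,B,B'$ are finite random variables and $B'$ determines $B$, then $\Ent(A\mid B)-\Ent(A\mid B')$ is the expected relative entropy of the law of $A$ given $B'$ from its law given $B$. We use the inequalities
\begin{equation}\label{kl}
\|\mu-\nu\|_1^2\le2D(\mu\|\nu),\qquad \sum(\sqrt\mu-\sqrt\nu)^2\le D(\mu\|\nu).
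\end{equation}
The first is Pinsker's inequality. The second follows by applying $-\log z\ge1-z$ with $z=\sqrt{\nu/\mu}$.

\begin{thebibliography}{99}

\bibitem{AFKS} N. Alon, E. Fischer, M. Krivelevich and M. Szegedy, \emph{Efficient testing of large graphs}, Combinatorica 20 (2000).

\bibitem{AS1} N. Alon and A. Shapira, \emph{Testing subgraphs in directed graphs}, J. Comput. System Sci. 69 (2004).

\bibitem{AS2} N. Alon and A. Shapira, \emph{A characterization of easily testable induced subgraphs}, Combin. Probab. Comput. 15 (2006).

\bibitem{AS3} N. Alon and A. Shapira, \emph{Every monotone graph property is testable}, SIAM J. Comput. 38 (2008).

\bibitem{AS4} N. Alon and A. Shapira, \emph{A characterization of the (natural) graph properties testable with one-sided error}, SIAM J. Comput. 37 (2008).

\bibitem{AT} T. Austin and T. Tao, \emph{Testability and repair of hereditary hypergraph properties}, Random Structures Algorithms 36 (2010); arXiv:0801.2179.

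\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. 47 (1993).

\bibitem{CF} D. Conlon and J. Fox, \emph{Bounds for graph regularity and removal lemmas}, Geom. Funct. Anal. 22 (2012); arXiv:1107.4829.

\bibitem{CF2} D. Conlon and J. Fox, \emph{Graph removal lemmas}, in Surveys in Combinatorics 2013; arXiv:1211.3487.

\bibitem{Er} P. Erd\H os, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. 2 (1964).

\bibitem{ER} P. Erd\H os and R. Rado, \emph{Combinatorial theorems on classifications of subsets of a given set}, Proc. London Math. Soc. (3) 2 (1952).

\bibitem{Fox} J. Fox, \emph{A new proof of the graph removal lemma}, Ann. of Math. 174 (2011).

\bibitem{FK} A. Frieze and R. Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica 19 (1999).

\bibitem{GS} L. Gishboliner and A. Shapira, \emph{Polynomial property testing}, Comput. Sci. Rev. 58 (2025); arXiv:2508.16878.

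\bibitem{Gow} W. T. Gowers, \emph{Lower bounds of tower type for Szemer\'edi's uniformity lemma}, Geom. Funct. Anal. 7 (1997).

\bibitem{MS} G. Moshkovitz and A. Shapira, \emph{A tight bound for hypergraph regularity}, Geom. Funct. Anal. 29 (2019).

\bibitem{OAI} OpenAI, \emph{Polynomial removal fails for ordered binary matrices}, preprint (2026), github.com/openai/math.

\bibitem{RS} V. R\"odl and M. Schacht, \emph{Generalizations of the removal lemma}, Combinatorica 29 (2009).

\bibitem{RSz} I. Z. Ruzsa and E. Szemer\'edi, \emph{Triple systems with no six points carrying three triangles}, Colloq. Math. Soc. J\'anos Bolyai 18 (1978).

\bibitem{Tao} T. Tao, \emph{A variant of the hypergraph removal lemma}, J. Combin. Theory Ser. A 113 (2006).

\bibitem{Tow} H. Towsner, \emph{A removal lemma for ordered hypergraphs}, arXiv:2101.09769.

\bibitem{Wang} Z. Wang, \emph{A four-by-four obstruction to polynomial removal for ordered binary matrices}, arXiv:2610.15370.

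\end{thebibliography}

\end{document}
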